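\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathfrak{c}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\li}{\ell_\infty}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Subspaces of indecomposable Banach spaces]
{A characterization of the subspaces of indecomposable Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Banach space is isomorphic to a subspace of an indecomposable Banach space if and only if it does not contain $\li$. This answers a question of Argyros and Haydon. Koszmider and Silber obtained such embeddings for spaces of density at most continuum with no quotient isomorphic to $\li$. Our embedding is isometric, the superspace is a $C(K)$ with few operators, and no additional set-theoretic axioms are used. In particular, ZFC proves that there are indecomposable Banach spaces of arbitrarily large density, which was known under the generalized continuum hypothesis. Along the way we show that $C(B_{X^*})$ contains $\li$ only if $X$ does.
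\end{abstract}

\maketitle

\section{Introduction}

An infinite dimensional Banach space is indecomposable if it is not the direct sum of two closed infinite dimensional subspaces. The first examples, due to Gowers and Maurey \cite{gm}, have no decomposable subspaces at all. Later it turned out that indecomposable spaces can contain any given separable reflexive space \cite{ar} and can be of the form $C(K)$ \cite{few, plebanek}. They cannot contain $\li$, which is isomorphic to its square and is complemented wherever it embeds. Argyros and Haydon asked whether this is the only restriction.

\begin{question}[{\cite[p.~1502]{ah}}]\label{q-ah}
Does every Banach space without an isomorphic copy of $\li$ embed into an indecomposable Banach space?
\end{question}

The closest earlier result is that of Koszmider and Silber \cite{ks}. They proved that if $X$ has density at most the continuum $\cc$ and has no \emph{quotient} isomorphic to $\li$, then $X$ embeds isometrically into an indecomposable $C(K)$ of density at most $\cc$. They left Question \ref{q-ah} open even for spaces of density $\cc$. They also left open whether their $C(K)$ can be made to have \emph{few operators}, meaning that every operator on it is the sum of a multiplication by a continuous function and a weakly compact operator.

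We answer Question \ref{q-ah} completely.

\begin{theorem}\label{main}
The following are equivalent for every Banach space $X$.
\begin{enumerate}
\item $X$ has no subspace isomorphic to $\li$.
\item $X$ is isomorphic to a subspace of an indecomposable Banach space.
\item $X$ is isometric to a subspace of an indecomposable space $C(K)$ with few operators, where $K$ is compact, Hausdorff and connected.
\end{enumerate}
If $X$ has density at most $\kappa\geq\omega$, then the space in (3) can be taken of density at most $(\kappa^\omega)^{++}$.
\end{theorem}

\begin{proof}
We have seen that (3)$\Rightarrow$(2)$\Rightarrow$(1). Assume (1) and let $L$ be the dual ball $B_{X^*}$ with the weak$^*$ topology. It is connected and has weight at most $\kappa$, and $X$ embeds isometrically into $C(L)$. By Proposition \ref{dual-ball}, $C(L)$ does not contain $\li$. Apply Theorem \ref{main-top} below with $\nu=(\kappa^\omega)^+$. Composition with the surjection $K\to L$ embeds $C(L)$ isometrically into $C(K)$.
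\end{proof}

\begin{theorem}\label{main-top}
Let $\nu\geq\omega_2$ be a regular cardinal with $\nu^\omega=\nu$. Suppose that $L$ is a nonempty connected compact Hausdorff space of weight at most $\nu$ and that $C(L)$ does not contain $\li$. Then $L$ is a continuous image of a connected compact Hausdorff space $K$ of weight at most $\nu^+$ such that $C(K)$ has few operators and is indecomposable.
\end{theorem}

\begin{proof}
Let $K$ be as in Definition \ref{def-K}. It maps onto $L$ and is connected by Lemma \ref{connected}, and $C(K)$ has few operators by Proposition \ref{few-op}. For connected $K$, having few operators implies indecomposability (\cite{few}; see \cite[Theorem 1.2]{kss}).
\end{proof}

Theorem \ref{main} applies to $\ell_1(\cc)$, and to the $1$-separably injective space without copies of $\li$ obtained consistently in \cite{ak}, which was proposed in \cite{ks} as a test case. It also has the following consequence. Koszmider, Shelah and \'Swi\c etek \cite{kss} proved it under the generalized continuum hypothesis and asked whether that hypothesis can be dropped.

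\begin{theorem}
There are indecomposable Banach spaces of arbitrarily large density. They can be taken of the form $C(K)$ with few operators.
\end{theorem}

\begin{proof}
Apply Theorem \ref{main} to $\ell_2(\kappa)$.
\end{proof}

We now describe the method and the contents of the sections. The construction of \cite{ks}, which goes back to Haydon \cite{haydon}, adds functions one at a time while keeping certain pairs of countable sets unseparated. It finds such pairs because $B_{X^*}$ does not contain $\beta\N$, and this is where the hypothesis on quotients enters. We use a linear obstruction instead: an unwanted operator on $C(K)$ will produce a copy of $\li$ in $C(K)$.

Section 2 fixes the notation and Section 3 collects facts about operators on $\li$. In Section 4 we show that passing from $X$ to $C(B_{X^*})$ does not create copies of $\li$. This is related to Drewnowski's theorem \cite{drew}, which gives the same conclusion for injective tensor products.

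Sections 5 and 6 contain the construction. To each sequence $(f_n)$ in $C(K)$ with $\sum_n|f_n|\leq1$ we attach many families of new coordinates $z_a$, indexed by $a\in B_{\li}$. One should think of $z_a$ as a candidate for $\sum_n a(n)f_n$. The map $a\mapsto z_a$ is not required to be linear. We only require that certain failures of linearity in different families have disjoint supports. These requirements are distributed by a strong coloring of pairs, which exists in ZFC by results of Shelah \cite{sh572} and Rinot \cite{rinot}. The use of such colorings to restrict operators goes back to Shelah and Stepr\=ans \cite{ss}.

On any $\omega_1$ coordinates the requirements are mild, and from this we deduce that $C(K)$ does not contain $\li$. In Section 7 we see that, taken all together, they force each operator to act as a multiplication on the failures of linearity of one of the families. What remains of the operator then induces a linear map on $\li$, and Rosenthal's theorem applies.

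Our superspaces have density greater than $\cc$, so for the spaces covered by \cite{ks} the theorem proved there gives a smaller superspace. We do not know the answer to the following.

\begin{question}
Does every Banach space of density $\cc$ without a copy of $\li$ embed into an indecomposable Banach space of density $\cc$?
\end{question}

\section{Notation and terminology}

We work in ZFC. Banach spaces are real, operators are linear and bounded, and compact spaces are Hausdorff. The closed unit ball of $X$ is $B_X$, and dual balls carry the weak$^*$ topology. A Banach space is \emph{$\li$-free} if it has no subspace isomorphic to $\li$. The unit vectors of $\li$ are $e_n$, $n\in\N=\{0,1,\dots\}$. For $M\subseteq\N$, $\li(M)$ is the subspace of sequences vanishing off $M$. Sums of disjointly supported elements of $\li$ are taken coordinatewise. Functions $f,g$ are \emph{disjoint} if $fg=0$.

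A function $f$ on a subset $K$ of a product \emph{depends on} a set $N$ of coordinates if $f(p)=f(q)$ for all $p,q\in K$ with $p|N=q|N$. Suppose that $K$ is a compact subset of a product of real lines. If $f\in C(K)$ depends on $N$, then $f(p)$ is a continuous function of $p|N$. By the Stone--Weierstrass theorem each $f\in C(K)$ depends on a countable set, and the functions depending on a fixed countable set form a separable subspace. In particular each $f\in C(B_{X^*})$ depends on a separable subspace of $X$, and those depending on a fixed separable subspace form a separable space. A function on a \emph{full} product which depends on $N$ and on $N'$ also depends on $N\cap N'$.

\section{Operators on $\li$}

\begin{proposition}[Rosenthal {\cite[Section 1]{rosenthal}}]\label{ros}\leavevmode
\begin{enumerate}
\item If $X$ is $\li$-free and $V:\li\to X$ is an operator, then $\|Ve_n\|\to0$.
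\item If $t_{n,m}\geq0$, $\sup_n\sum_m t_{n,m}<\infty$ and $\varepsilon>0$, then there is an infinite $M\subseteq\N$ such that $\sum_{m\in M\setminus\{n\}}t_{n,m}<\varepsilon$ for all $n\in M$.
\end{enumerate}
\end{proposition}

The next lemma is a standard consequence.

\begin{lemma}\label{series}
Let $V_k:\li\to X_k$, $k\in\N$, be operators into $\li$-free spaces. Every infinite subset of $\N$ has an infinite subset $M$ such that, for all $k\in\N$ and $a\in\li(M)$,
$$\sum_{n\in M}\|V_ke_n\|<\infty\quad\text{and}\quad V_ka=\sum_{n\in M}a(n)V_ke_n.$$
In particular each $V_k[\li(M)]$ is separable.
\end{lemma}

\begin{proof}
If $a_n\in B_{\li}$ are disjointly supported, then $\|V_ka_n\|\to0$, by Proposition \ref{ros}(1) applied to $b\mapsto V_k(\sum b(n)a_n)$. So if an infinite set is split into infinitely many infinite pieces, the norms of the restrictions of $V_k$ to the pieces tend to zero. Hence inside the given set there are infinite sets $M_0\supseteq M_1\supseteq\cdots$ with $\|V_k|\li(M_j)\|\leq2^{-j}$ for $k\leq j$. Choose $n_0<n_1<\cdots$ with $n_j\in M_j$ and let $M=\{n_j:j\in\N\}$.
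\end{proof}

\begin{lemma}\label{dichotomy}
Let $\mathcal P$ be a partial order in which countable sets have upper bounds. Let $\rho_N$, $N\in\mathcal P$, be seminorms on $\li$ with $\rho_{N'}\leq\rho_N$ for $N\leq N'$. Suppose that for each $a\in\li$ we are given $N(a)\in\mathcal P$ with $\rho_{N(a)}(a)=0$. Then one of the following holds.
\begin{enumerate}[(a)]
\item There are $N\in\mathcal P$ and an infinite $M$ such that $\rho_N$ vanishes on $\li(M)$.
\item There are $\varepsilon>0$, $N_0\leq N_1\leq\cdots$ and disjointly supported $a_n\in B_{\li}$ such that $\rho_{N_n}(a_n)>\varepsilon$ and $N(a_n)\leq N_{n+1}$ for all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that (b) fails. Let $\varepsilon>0$ and split an infinite set into infinitely many infinite pieces. For some piece $M'$ and some $N$ we have $\rho_N\leq\varepsilon$ on $B_{\li(M')}$, since otherwise we could construct the objects in (b) recursively, with $a_n$ supported in the $n$-th piece. So there are infinite sets $M_0\supseteq M_1\supseteq\cdots$ and $N_k\in\mathcal P$ with $\rho_{N_k}\leq2^{-k}$ on $B_{\li(M_k)}$. Take an infinite $M$ with each $M\setminus M_k$ finite, and $N$ above all $N_k$ and all $N(e_n)$. Then $\rho_N\leq2^{-k}$ on $B_{\li(M)}$ for every $k$.
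\end{proof}

\section{Copies of $\li$ and dual balls}

\subsection{Functions which are affine on fibers}

The following lemma was suggested by the fact that maps from products into $\beta\N$ tend to depend on one coordinate (see \cite{farah}).

\begin{lemma}\label{affine}
Let $X$ be a Banach space and $U:\li\to C(B_{X^*})$ an operator. There are a closed separable subspace $Y\subseteq X$ and an infinite $M$ such that for $a\in\li(M)$ the function $Ua$ is affine on each fiber of the restriction map $B_{X^*}\to B_{Y^*}$.
\end{lemma}

\begin{proof}
For closed separable subspaces $Y\subseteq X$ put
$$\rho_Y(a)=\sup\big\{|Ua(p)+Ua(q)-2Ua(\tfrac{p+q}2)|:p,q\in B_{X^*},\ p|Y=q|Y\big\}.$$
Apply Lemma \ref{dichotomy}, assigning to $a$ a subspace on which $Ua$ depends. Alternative (a) gives the conclusion. So suppose that we have $\varepsilon$, $Y_n$ and $a_n$ as in (b), and let $p_n,q_n$ witness $\rho_{Y_n}(a_n)>\varepsilon$. For $f\in C(B_{X^*})$ put
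$$\mu_{ij}(f)=f(\tfrac{p_i+p_j}2)-f(\tfrac{p_i+q_j}2)-f(\tfrac{q_i+p_j}2)+f(\tfrac{q_i+q_j}2).$$
Then $\mu_{ij}=\mu_{ji}$ and $|\mu_{jj}(Ua_j)|>\varepsilon$. Also $\mu_{ij}(Ua_n)=0$ for $n<j$, because then $Ua_n$ depends on $Y_j$.

Let $\eta=\varepsilon/8$ and $Vb=U(\sum b(n)a_n)$. We pass to a subsequence three times: by Lemma \ref{series} for the functionals $\mu_{ij}\circ V$, by thinning out, and by Ramsey's theorem. After renumbering we have, for some $\gamma\in\R$:
\begin{itemize}
\item $\mu_{ij}(Vb)=\sum_nb(n)\mu_{ij}(Ua_n)$ for all $i,j$ and $b\in\li$;
\item $\sum_{n>j}|\mu_{ij}(Ua_n)|<\eta$ for $i\leq j$;
\item $|\mu_{ij}(Ua_j)-\gamma|<\eta$ for $i<j$.
\end{itemize}
Let $b$ be the characteristic function of the even numbers, $f=Vb$ and $m_{ij}=\mu_{ij}(f)$. For $i<j$ we get $|m_{ij}|<\eta$ if $j$ is odd, and $|m_{ij}-\gamma|<2\eta$ if $j$ is even. Moreover $|m_{jj}|>7\eta$ for even $j$.

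The map $p\mapsto f(\frac{p+\,\cdot\,}{2})$ from $B_{X^*}$ to $C(B_{X^*})$ is continuous, so its range is norm compact. Hence there are even $i<k$ with $|m_{ij}-m_{kj}|<\eta$ for all $j$. For $j=i+1$ this gives $|m_{jk}|<2\eta$. Therefore $|\gamma|<4\eta$, so $|m_{ik}|<6\eta$, and so $|m_{kk}|<7\eta$, a contradiction.
\end{proof}

\subsection{A splitting lemma}

Weak$^*$ continuous selections of extensions of functionals correspond to extensions of $C(K)$-valued operators, as observed by Zippin (see \cite{zippin}). We shall only have continuity at zero.

\begin{lemma}\label{split}
Let $Q:W\to\li$ be a surjective operator with separable kernel $Y$. Suppose that $s:B_{Y^*}\to W^*$ is a bounded map such that $s(u)|Y=u$ for all $u$, and $s(u_k)\to0$ weak$^*$ whenever $u_k\to0$ weak$^*$. Then there are an infinite $M$ and an operator $J:\li(M)\to W$ with $QJa=a$ for all $a\in\li(M)$.
\end{lemma}

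\begin{proof}
Let $|u|=\sum2^{-k}|u(y_k)|$, where $(y_k)$ is dense in $B_Y$. This norm on $Y^*$ induces the weak$^*$ topology on $B_{Y^*}$. Let $S=\frac12B_{Y^*}$ and let $S_0\subseteq S$ be countable and dense. The countably many functionals
$$g(u,v)=s(u)-s(v)-s(u-v),\qquad u,v\in S_0,$$
lie in $Y^\perp=Q^*[\li^*]$. By Lemma \ref{series}, after replacing $\li$ with some $\li(M)$ and $W$ with $Q^{-1}[\li(M)]$, we may assume that they lie in $Q^*[\ell_1]$. Then so does
$$\Delta(u,v,w)=s(u-w)-s(v-w)-s(u-v)=g(u,v)+g(v,w)-g(u,w)$$
for $u,v,w\in S_0$. Along any sequence of triples whose diameters tend to zero, $\Delta$ tends to zero weak$^*$. As $Q$ is onto, the corresponding elements of $\ell_1$ tend to zero weakly, and so in norm by Schur's theorem. Thus
\begin{equation}\label{schur}
\lim_{\delta\to0}\ \sup\{\|\Delta(u,v,w)\|:u,v,w\in S_0,\ |u-v|\leq\delta,\ |u-w|\leq\delta\}=0.
\end{equation}

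Call a bounded map $\sigma:S_0\to W^*$ \emph{$\eta$-good} if $\sigma(u)|Y=u$ for all $u$ and there is $\delta>0$ such that
$$\|\sigma(u)-\sigma(v)-s(u-v)\|\leq\eta\quad\text{whenever }|u-v|\leq\delta.$$
We claim that if $\sigma$ is $\eta$-good and $\eta'>0$, then there is an $\eta'$-good $\sigma'$ with $\sup_u\|\sigma'(u)-\sigma(u)\|\leq\eta$. Take a witness $\delta$ for $\sigma$ so small that the supremum in \eqref{schur} is at most $\eta'/2$. Take a finite continuous partition of unity $(\varphi_i)$ on $S$ and points $w_i\in S_0$ such that $\varphi_i(u)=0$ when $|u-w_i|>\delta$. Put
$$\sigma'(u)=\sum_i\varphi_i(u)\big(\sigma(w_i)+s(u-w_i)\big).$$
Then $\sigma'(u)|Y=u$ and $\|\sigma'(u)-\sigma(u)\|\leq\eta$. Furthermore $\sigma'(u)-\sigma'(v)-s(u-v)$ equals
$$\sum_i\varphi_i(u)\Delta(u,v,w_i)+\sum_i\big(\varphi_i(u)-\varphi_i(v)\big)\big(\sigma(w_i)+s(v-w_i)\big).$$
The first sum has norm at most $\eta'/2$ if $|u-v|\leq\delta$. The second tends to zero uniformly as $|u-v|\to0$. This proves the claim.

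The map $s|S_0$ is $\eta$-good for some $\eta$. Applying the claim successively with $\eta'=2^{-k}$ we obtain a uniformly convergent sequence, whose limit $\sigma$ is $\eta$-good for every $\eta>0$. Let $x\in W$. Since $s(u-v)(x)\to0$ as $|u-v|\to0$, the function $u\mapsto\sigma(u)(x)$ is uniformly continuous on $S_0$. So it extends to a function $Rx\in C(S)$. This defines an operator $R:W\to C(S)$ with $Ry(u)=u(y)$ for $y\in Y$. In particular $R$ is an isomorphism on $Y$.

Now $R$ induces an operator from $\li$ into the separable space $C(S)/R[Y]$. By Lemma \ref{series} there are an infinite $M$ and $h_n\in C(S)$, $n\in M$, such that $\sum\|h_n\|<\infty$ and $Rx-\sum a(n)h_n\in R[Y]$ whenever $Qx=a\in\li(M)$. So for each $a\in\li(M)$ there is exactly one $x\in W$ with $Qx=a$ and $Rx=\sum a(n)h_n$. Call it $Ja$. The map $J$ is linear and has closed graph.
\end{proof}

\subsection{Continuous functions on the dual ball}

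\begin{proposition}\label{dual-ball}
If a Banach space $X$ is $\li$-free, then so is $C(B_{X^*})$.
\end{proposition}

\begin{proof}
Let $U:\li\to C(B_{X^*})$ be an operator. We shall find an infinite $M$ with $U[\li(M)]$ separable. By Lemma \ref{affine} we may assume that all the functions $Ua$ are affine on the fibers of $B_{X^*}\to B_{Y^*}$, where $Y$ is closed and separable.

For $p\in X^*$ with $t=1-\|p\|>0$ define an operator $U_p:\li\to C(B_{X^*})$ by
$$U_pa(q)=\big(Ua(p+tq)-Ua(p)\big)/t.$$
On the ball of $Y^\perp=(X/Y)^*$ this function is affine and weak$^*$ continuous, and it vanishes at $0$. By the Banach--Dieudonn\'e theorem it is given there by an element $T_pa$ of $X/Y$. This defines an operator $T_p:\li\to X/Y$.

We claim that every infinite $M$ has an infinite subset $M'$ with $T_p[\li(M')]$ separable. Let
$$W=\{(x,a)\in X\oplus\li(M):x+Y=T_pa\},\qquad Q(x,a)=a.$$
Then $Q$ maps $W$ onto $\li(M)$ and its kernel is $Y$. For $u\in B_{Y^*}$ choose an extension $q_u\in B_{X^*}$ and put $s(u)(x,a)=q_u(x)-U_pa(q_u)$. For $(x,a)\in W$ the continuous function $q\mapsto q(x)-U_pa(q)$ vanishes on $B_{Y^\perp}$. If $u_k\to0$ weak$^*$, then all cluster points of $(q_{u_k})$ lie in $B_{Y^\perp}$, so $s(u_k)\to0$ weak$^*$. By Lemma \ref{split}, $T_p$ factors through $X$ on $\li(M'')$ for some infinite $M''\subseteq M$. The claim now follows from Lemma \ref{series}.

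Choose a countable subset $P$ of the open unit ball of $X^*$ such that, for each rational $\theta\in(0,1)$, the restrictions to $Y$ of the elements of $P\cap\theta B_{X^*}$ are dense in $\theta B_{Y^*}$. By the claim and diagonalization there are an infinite $M$ and a closed separable subspace $Y'\supseteq Y$ with $T_p[\li(M)]\subseteq Y'/Y$ for all $p\in P$.

Fix $a\in\li(M)$, a rational $\theta\in(0,1)$ and $q\in(Y')^\perp$ with $\|q\|\leq1-\theta$. Consider the continuous function $\psi(p)=Ua(p+q)-Ua(p)$ on $\theta B_{X^*}$. Since $Ua$ is affine on fibers, $\psi$ depends on $Y$, and so it is a continuous function of $p|Y$. For $p\in P\cap\theta B_{X^*}$ we have $\psi(p)=q(T_pa)=0$. Hence $\psi=0$. Thus $Ua$ is constant on every segment in $\theta B_{X^*}$ parallel to $(Y')^\perp$. Letting $\theta\to1$ we see that $Ua$ depends on $Y'$. So $U[\li(M)]$ is separable.
\end{proof}

\section{Relations and colorings}

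\subsection{Relations}

Let $I=B_{\li}$, regarded as an index set of cardinality $\cc$, and let $Z=[-3,3]^I$. Let $D=B_{\ell_1}$ with the weak$^*$ topology given by $c_0$, that is, the topology of coordinatewise convergence.

\begin{definition}
A \emph{relation} is a linear function $r:\ell_1\times\R^I\to\R$ of the form
$$r(d,z)=\sum_{a\in I}t_a\big(z(a)-\langle d,a\rangle\big),$$
where $\supp r=\{a:t_a\neq0\}$ is finite and $\sum_at_aa\in c_0$. The vector space of all relations is denoted by $\RR$. A map $s:D\to Z$ \emph{solves} $r$ if $r(d,s(d))=0$ for all $d\in D$.
\end{definition}

We have $|\RR|=\cc$, and each relation is continuous on $D\times Z$ because $\sum t_aa\in c_0$. The map $\hat s:D\to Z$ given by $\hat s(d)(a)=\langle d,a\rangle$ solves all relations, but it is not continuous.

\begin{lemma}\label{solve}\leavevmode
\begin{enumerate}
\item For every countable $\RR_0\subseteq\RR$ there is a continuous $s:D\to[-2,2]^I$ which solves all $r\in\RR_0$.
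\item Let $\RR_0\subseteq\RR$ be finite, let $(d_0,z_0)\in D\times Z$ satisfy $r(d_0,z_0)=0$ for all $r\in\RR_0$, and let $O$ be a neighborhood of $z_0$. There is a continuous $s:D\to Z$ with $s(d_0)\in O$ which solves all $r\in\RR_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Y\subseteq\li$ be the closed span of $c_0$ and the supports of the members of $\RR_0$. As $Y$ is separable, Sobczyk's theorem \cite{sobczyk} gives a projection $P$ of $Y$ onto $c_0$ of norm at most $2$. Put $s(d)(a)=\langle d,Pa\rangle$ for $a\in I\cap Y$, and $s(d)(a)=0$ otherwise.

(2) Let $s_0$ be given by (1). Let $E\subseteq I$ be a finite set containing the supports of the members of $\RR_0$ and the coordinates of a basic neighborhood of $z_0$ inside $O$. For $\theta\in(0,1)$ choose a continuous $\varphi:D\to[0,\theta]$ with $\varphi(d_0)=\theta$ such that $\varphi(d)\neq0$ implies $|s_0(d)(a)-s_0(d_0)(a)|\leq1-\theta$ for all $a\in E$. Put
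$$s(d)(a)=s_0(d)(a)+\varphi(d)\big(z_0(a)-s_0(d_0)(a)\big)$$
for $a\in E$, and $s(d)(a)=0$ otherwise. If $\varphi(d)\neq0$, then
$$|s(d)(a)|\leq(1-\theta)+2(1-\varphi(d))+3\varphi(d)\leq3,$$
so $s$ maps into $Z$. It solves each $r\in\RR_0$ by linearity, as $r(0,z_0-s_0(d_0))=0$. For $\theta$ close to $1$ we have $s(d_0)\in O$.
\end{proof}

\subsection{A coloring by relations}

From now on $\nu\geq\omega_2$ is a regular cardinal with $\nu^\omega=\nu$, and $\lambda=\nu^+$. Thus $\cc\leq\nu$ and $\lambda^\omega=\lambda$.

\begin{proposition}[Shelah \cite{sh572}, Rinot \cite{rinot}]\label{pr1}
There is $c_1:[\lambda]^2\to\lambda$ with the following property. For every $\gamma<\lambda$, every family of $\lambda$ pairwise disjoint countable subsets of $\lambda$ has distinct members $C,C'$ such that $c_1(\beta,\beta')=\gamma$ for all $\beta\in C$ and $\beta'\in C'$.
\end{proposition}

This is the principle $\mathrm{Pr}_1(\lambda,\lambda,\lambda,\omega_1)$. The main result of \cite{rinot} gives $\mathrm{Pr}_1(\lambda,\lambda,\lambda,\chi)$ whenever $\lambda,\chi$ are regular, $\lambda>\chi^+$, and some nonreflecting stationary subset of $\lambda$ consists of ordinals of cofinality at least $\chi$. In our case the ordinals of cofinality $\nu$ form such a set. The next lemma follows Shelah's way of deriving $\mathrm{Pr}_0$ from $\mathrm{Pr}_1$ \cite[III, \S4]{shg}.

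\begin{lemma}\label{coloring}
There is $c:[\lambda]^2\to\RR$ with the following property. Let $r\in\RR$, let $H\subseteq\lambda$ have cardinality $\lambda$, and let $C_\alpha$, $\alpha\in H$, be pairwise disjoint countable subsets of $\lambda$ with $\alpha\in C_\alpha$. Then there are distinct $\alpha_0,\alpha_1,\ldots\in H$ such that for $i\neq j$ we have $c(\alpha_i,\alpha_j)=r$, and $c(\beta,\beta')=0$ for all other pairs $(\beta,\beta')\in C_{\alpha_i}\times C_{\alpha_j}$.
\end{lemma}

\begin{proof}
Fix distinct sets $x_\alpha\subseteq\nu$ for $\alpha<\lambda$. There are $\nu$ triples $(w,y,r)$ with $y\subseteq w\subseteq\nu$, $w$ countable and $r\in\RR$. Composing $c_1$ with a surjection, we may take these triples as its colors. If $c_1(\alpha,\beta)=(w,y,r)$, put $c(\alpha,\beta)=r$ when $x_\alpha\cap w=x_\beta\cap w=y$, and $c(\alpha,\beta)=0$ otherwise.

Given $r$, $H$ and $(C_\alpha)$, choose countable $w_\alpha\subseteq\nu$ with $x_\beta\cap w_\alpha\neq x_\alpha\cap w_\alpha$ for all $\beta\in C_\alpha\setminus\{\alpha\}$. Shrinking $H$, we may assume that $w_\alpha=w$ and $x_\alpha\cap w=y$ for all $\alpha\in H$. Call distinct $\alpha,\alpha'\in H$ adjacent if $c_1$ is constantly $(w,y,r)$ on $C_\alpha\times C_{\alpha'}$. It suffices to find infinitely many pairwise adjacent elements.

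Every $H'\subseteq H$ of size $\lambda$ has an element adjacent to $\lambda$ elements of $H'$. Otherwise, by regularity, we could choose $\lambda$ pairwise nonadjacent elements, contrary to Proposition \ref{pr1}. Choose such an element, pass to its neighbors in $H'$, and repeat.
\end{proof}

\section{The construction}

\subsection{The compact space}

Fix $c$ as in Lemma \ref{coloring} and $L$ as in Theorem \ref{main-top}. Regard $K_0=L\times[0,1]$ as a subset of $[0,1]^\Gamma$, where $|\Gamma|\leq\nu$. Let
$$\Omega=[0,1]^\Gamma\times Z^\lambda.$$
This is a product of intervals indexed by the disjoint union $\Gamma\cup(\lambda\times I)$. For $p\in\Omega$ and $\alpha<\lambda$ we write $p_\alpha\in Z$ for the $\alpha$-th component.

Partition $\lambda$ into sets $S_\xi$, $\xi<\lambda$, of cardinality $\lambda$, called \emph{blocks}. Put $\Gamma_\xi=\Gamma\cup\bigcup_{\eta<\xi}(S_\eta\times I)$ for $\xi\leq\lambda$. Each continuous map $\Omega\to D$ depends on countably many coordinates. So there are $\lambda$ such maps, and each depends on $\Gamma_\xi$ for some $\xi<\lambda$. We can therefore list them as $(F_\xi)_{\xi<\lambda}$ so that each is listed $\lambda$ times and $F_\xi$ depends on $\Gamma_\xi$. For $\alpha\in S_\xi$ and $r\in\RR$ put
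$$F^\alpha=F_\xi,\qquad r_\alpha(p)=r(F^\alpha(p),p_\alpha).$$
Each $r_\alpha$ is continuous on $\Omega$.

\begin{definition}\label{def-K}
$K$ is the set of all $p\in\Omega$ such that $p|\Gamma\in K_0$ and
\begin{equation}\label{eq-K}
r_\alpha(p)\,r_\beta(p)=0\quad\text{whenever $\alpha\neq\beta$ lie in one block and $r=c(\alpha,\beta)$}.
\end{equation}
The map $\pi:K\to K_0$ is given by $\pi(p)=p|\Gamma$.
\end{definition}

Clearly $K$ is compact and has weight at most $\lambda$.

\begin{definition}
Let $G\subseteq\Gamma$, $A\subseteq\lambda$ and $E\subseteq I$ be nonempty. The set of coordinates $N=G\cup(A\times E)$ is \emph{saturated} if $F^\alpha$ depends on $N$ for all $\alpha\in A$, and $\supp c(\alpha,\beta)\subseteq E$ for all distinct $\alpha,\beta\in A$.
\end{definition}

Increasing unions of saturated sets are saturated. Closing off in $\omega$ steps shows that every infinite set of coordinates lies in a saturated set of the same cardinality. If $N$ is saturated, $p\in K$, and $q\in\Omega$ agrees with $p$ on $N$, then $q$ satisfies \eqref{eq-K} for all $\alpha,\beta\in A$.

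\subsection{Sections and retractions}

Call a family $s=(s_\alpha)_{\alpha<\lambda}$ of maps $D\to Z$ \emph{admissible} if for any distinct $\alpha,\beta$ in one block at least one of $s_\alpha,s_\beta$ solves $c(\alpha,\beta)$. For such $s$ and $x\in K_0$, recursion on the blocks gives a unique point $p=\sigma_s(x)$ with
$$p|\Gamma=x,\qquad p_\alpha=s_\alpha(F^\alpha(p))\quad(\alpha<\lambda),$$
and this point lies in $K$.

For $A\subseteq\lambda$ let $\Sigma_A$ be the set of admissible $s$ such that $s_\alpha$ is continuous for all $\alpha\in A$. Suppose that $N=G\cup(A\times E)$ is saturated. For $\alpha\in A\cap S_\xi$ the map $F^\alpha$ depends on $N\cap\Gamma_\xi$, so induction on $\xi$ shows:
\begin{equation}\label{cont}
\text{for $s\in\Sigma_A$ the map $x\mapsto\sigma_s(x)|N$ is continuous and depends on $G$.}
\end{equation}

\begin{lemma}\label{sections}
Let $A\subseteq\lambda$ be countable, $p\in K$, and let $O$ be a neighborhood of $p$ in $\Omega$. There is $s\in\Sigma_A$ with $\sigma_s(\pi(p))\in O$.
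\end{lemma}

\begin{proof}
By induction on $\xi\leq\lambda$ we prove this for basic open sets $O$ which restrict only coordinates in $\Gamma_\xi$. For $\xi=0$ we only need $\Sigma_A\neq\emptyset$. For $\alpha\in A$ use Lemma \ref{solve}(1) to find a continuous $s_\alpha$ solving all $c(\alpha,\beta)$ with $\beta\in A\setminus\{\alpha\}$, and put $s_\alpha=\hat s$ for $\alpha\notin A$. Limit steps are trivial.

At step $\xi+1$ write $O=O'\cap\{q:q_\alpha\in O_\alpha\text{ for }\alpha\in H\}$, where $H\subseteq S_\xi$ is finite and $O'$ restricts only coordinates in $\Gamma_\xi$. Let $d_0=F_\xi(p)$. Define $s_\alpha$ for $\alpha\in S_\xi$ as follows.
\begin{itemize}
\item If $\alpha\in H$, use Lemma \ref{solve}(2) to find a continuous $s_\alpha$ with $s_\alpha(d_0)\in O_\alpha$ which solves those $c(\alpha,\beta)$, $\beta\in H\setminus\{\alpha\}$, that vanish at $(d_0,p_\alpha)$.
\item If $\alpha\in A\setminus H$, take a continuous $s_\alpha$ solving all $c(\alpha,\beta)$ with $\beta\in(A\cup H)\setminus\{\alpha\}$.
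\item Otherwise let $s_\alpha=\hat s$.
\end{itemize}
These maps satisfy the admissibility condition on $S_\xi$; for pairs in $H$ this holds because $p$ satisfies \eqref{eq-K}. The set
$$O''=O'\cap\{q:s_\alpha(F_\xi(q))\in O_\alpha\text{ for }\alpha\in H\}$$
is an open neighborhood of $p$, and membership in it depends on $\Gamma_\xi$. By the inductive hypothesis there is $s'\in\Sigma_A$ with $\sigma_{s'}(\pi(p))\in O''$. Put $s_\alpha=s'_\alpha$ for $\alpha\notin S_\xi$. Then $s\in\Sigma_A$, and $\sigma_s(\pi(p))$ agrees with $\sigma_{s'}(\pi(p))$ on $\Gamma_\xi$. Hence it lies in $O$.
\end{proof}

\begin{lemma}\label{connected}
The map $\pi$ is open and onto, and $K$ is connected.
\end{lemma}

\begin{proof}
Each $\sigma_s$ is a right inverse of $\pi$. Let $O\subseteq\Omega$ be basic open and $p\in O\cap K$. Take a countable saturated $G\cup(A\times E)$ containing the coordinates restricted by $O$, and $s$ as in Lemma \ref{sections}. By \eqref{cont}, $\sigma_s^{-1}[O]$ is an open neighborhood of $\pi(p)$ contained in $\pi[O\cap K]$. So $\pi$ is open.

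We show by induction that $K_\xi=\{p|\Gamma_\xi:p\in K\}$ is connected for $\xi\leq\lambda$. This holds for $K_0$, and at limit steps we have an inverse limit of continua. Consider a point of $K_\xi$ at which $F_\xi$ has value $d$. The fiber of $K_{\xi+1}$ over it consists of all $(z_\alpha)\in Z^{S_\xi}$ such that $r(d,z_\alpha)r(d,z_\beta)=0$ whenever $r=c(\alpha,\beta)$, since any such family can be continued to a point of $K$ using $\hat s$. As
$$r\big(d,(1-t)\hat s(d)+tz\big)=t\,r(d,z),$$
the fiber is star-shaped. A compact space which maps continuously onto a connected space with connected fibers is connected.
\end{proof}

\begin{lemma}\label{retraction}
Let $N=G\cup(A\times E)$ be countable and saturated, and let $\F\subseteq C(K)$ have cardinality at most $\omega_1$. There is a map $\sigma:K\to K$, not necessarily continuous, such that
\begin{enumerate}
\item $\sigma(p)$ agrees with $p$ on $\Gamma\cup N$ for all $p\in K$;
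\item $f\circ\sigma$ is continuous and depends on $\Gamma\cup N$ for all $f\in\F$.
\end{enumerate}
If $\alpha^*$ is a given element of a block disjoint from $A$, we can also have $\sigma(p)_{\alpha^*}(0)=1$ for all $p\in K$.
\end{lemma}

\begin{proof}
Take a saturated $N'=G'\cup(A'\times E')\supseteq N$ of cardinality at most $\omega_1$ on which all $f\in\F$ depend. Well-order $A'\setminus A$ so that each element has countably many predecessors. For $\alpha\in A'\setminus A$ use Lemma \ref{solve}(1) to choose a continuous $s_\alpha$ which solves $c(\alpha,\beta)$ for every $\beta$ in the block of $\alpha$ that belongs to $A$ or precedes $\alpha$ in this well-order. If $\alpha^*$ is given, include it in $A'$ and put it first. Then it has nothing to solve, and we let $s_{\alpha^*}(d)(a)=1$ for all $d$ and $a$. For $\alpha\notin A'$ let $s_\alpha=\hat s$.

Define $q=\sigma(p)$ as follows. Let $q|\Gamma=p|\Gamma$. For $\alpha\in A$ let $q_\alpha$ be equal to $p_\alpha$ on $E$ and to $0$ off $E$. For $\alpha\notin A$ let $q_\alpha=s_\alpha(F^\alpha(q))$, by recursion on the blocks. Then \eqref{eq-K} holds at $q$ for pairs in $A$ by saturation, and for all other pairs by the choice of the maps $s_\alpha$. So $q\in K$.

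For $\alpha\in A'\cap S_\xi$ the map $F^\alpha$ depends on $N'\cap\Gamma_\xi$. By induction on $\xi$, each coordinate of $\sigma(p)$ in $N'$ is a continuous function of $p$ which depends on $\Gamma\cup N$. This gives (2).
\end{proof}

\subsection{No copies of $\li$}

\begin{proposition}\label{free}
$C(K)$ is $\li$-free.
\end{proposition}

\begin{proof}
First note that $C(K_0)=C([0,1],C(L))$ is $\li$-free. Indeed, given an operator from $\li$ into it, apply Lemma \ref{series} to its compositions with the evaluations at rationals. We get an infinite $M$ and a closed separable $Y\subseteq C(L)$ such that $\li(M)$ is mapped into the separable space $C([0,1],Y)$.

Let $U:\li\to C(K)$ be an operator. For countable saturated $N$ put
$$\rho_N(a)=\sup\{|Ua(p)-Ua(q)|:p,q\in K\text{ agree on }\Gamma\cup N\}.$$
Apply Lemma \ref{dichotomy}, assigning to $a$ a countable saturated set on which $Ua$ depends.

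\medskip\noindent\textbf{Step 1. Alternative (b) is impossible.}
We use an almost disjoint family, as in \cite{haydon, few}. Suppose that $\varepsilon$, $N_n$ and $a_n$ are as in (b), and let $p_n,q_n$ witness $\rho_{N_n}(a_n)>\varepsilon$. Put $N=\bigcup_nN_n$ and $\mu_n(f)=f(p_n)-f(q_n)$. If $(p,q)$ is a cluster point of $((p_n,q_n))_n$, then $p$ and $q$ agree on $\Gamma\cup N$. So $\mu_n(f)\to0$ for every $f\in C(K)$ which depends on $\Gamma\cup N$.

Since $\sum_m|\mu_n(Ua_m)|\leq2\|U\|$, Proposition \ref{ros}(2) gives an infinite $M$ with
$$\sum_{m\in M\setminus\{n\}}|\mu_n(Ua_m)|<\varepsilon/2\qquad(n\in M).$$
Let $M_\iota$, $\iota<\omega_1$, be infinite subsets of $M$ with finite pairwise intersections, and let $b_\iota$ be their characteristic functions. Put $Vb=U(\sum b(m)a_m)$. Let $\sigma$ be given by Lemma \ref{retraction} for $N$ and $\F=\{Vb_\iota:\iota<\omega_1\}$. Define $\phi_n\in\li^*$ by
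$$\phi_n(b)=Vb(\sigma(p_n))-Vb(\sigma(q_n)).$$
Then $\phi_n(b_\iota)\to0$ for every $\iota$. Also $\phi_n(e_m)=\mu_n(Ua_m)$, because $Ua_m$ depends on $N$.

The functional $\psi_n(b)=\phi_n(b)-\sum_mb(m)\phi_n(e_m)$ vanishes on $c_0$, so $\sum_\iota|\psi_n(b_\iota)|\leq\|\psi_n\|$. Hence there is $\iota$ with $\psi_n(b_\iota)=0$ for all $n$. For all $n\in M_\iota$ we then have $|\phi_n(b_\iota)|=|\sum_{m\in M_\iota}\mu_n(Ua_m)|>\varepsilon/2$, a contradiction.

\medskip\noindent\textbf{Step 2. Alternative (a) implies that $U$ is not an embedding.}
Suppose that $M$ is infinite, $N=G\cup(A\times E)$ is countable and saturated, and $Ua$ depends on $\Gamma\cup N$ for all $a\in\li(M)$. By \eqref{cont}, the maps $x\mapsto\sigma_s(x)|N$, $s\in\Sigma_A$, can be viewed as continuous maps between two fixed compact metric spaces. So there is a countable $\Sigma\subseteq\Sigma_A$ whose maps are uniformly dense among them.

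For $s\in\Sigma$ the formula $V_sa=Ua\circ\sigma_s$ defines an operator from $\li(M)$ into $C(K_0)$. By Lemma \ref{series} there are an infinite $M'\subseteq M$ and a countable $G'\subseteq\Gamma$ such that $V_sa$ depends on $G'$ for all $s\in\Sigma$ and $a\in\li(M')$.

Let $p,q\in K$ agree on $G'\cup N$, and put $x=\pi(p)$ and $y=\pi(q)$. By Lemma \ref{sections} there are $s^k\in\Sigma$ with $\sigma_{s^k}(x)|N\to p|N=q|N$. By \eqref{cont} we have $\sigma_{s^k}(y)|N=\sigma_{s^k}(x)|N$. So for $a\in\li(M')$,
$$Ua(p)=\lim_kV_{s^k}a(x)=\lim_kV_{s^k}a(y)=Ua(q).$$
Thus all members of $U[\li(M')]$ depend on the countable set $G'\cup N$, and $U[\li(M')]$ is separable.
\end{proof}

\section{Operators on $C(K)$}

In this section $T$ is a fixed operator on $C(K)$, and the functions $r_\alpha$ are regarded as elements of $C(K)$.

\begin{lemma}\label{rigid}
Every block $S_\xi$ has an element $\alpha$ such that for all $r\in\RR$ and $p\in K$,
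$$r_\alpha(p)=0\quad\text{implies}\quad(Tr_\alpha)(p)=0.$$
\end{lemma}

\begin{proof}
Suppose not. As $|\RR\times\R|<\lambda$, there are $r\in\RR$, $\gamma\neq0$, a set $H\subseteq S_\xi$ of cardinality $\lambda$ and points $p^\alpha\in K$ such that
$$r_\alpha(p^\alpha)=0,\qquad(Tr_\alpha)(p^\alpha)=\gamma\qquad(\alpha\in H).$$
For $\alpha\in H$ choose a countable saturated set $N_\alpha=G_\alpha\cup(A_\alpha\times E_\alpha)$ on which $Tr_\alpha$ depends, with $\alpha\in A_\alpha$ and $\supp r\subseteq E_\alpha$. Since $\nu^\omega<\lambda$, the $\Delta$-system lemma \cite[II.1.6]{kunen} and counting allow us to shrink $H$, keeping its cardinality, so that:
\begin{itemize}
\item $A_\alpha\cap A_{\alpha'}=A$ for all distinct $\alpha,\alpha'\in H$, and $H\cap A=\emptyset$;
\item $G_\alpha=G$ and $E_\alpha=E$ for all $\alpha\in H$;
\item all the points $p^\alpha$ agree on $G\cup(A\times E)$.
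\end{itemize}
Apply Lemma \ref{coloring} to $r$ and the sets $C_\alpha=A_\alpha\setminus A$ to obtain $\alpha_0,\alpha_1,\dots$.

Define $q\in\Omega$ as follows. Let $q|\Gamma=p^{\alpha_0}|\Gamma$. For $\beta\in A_{\alpha_i}$ let $q_\beta$ be equal to $p^{\alpha_i}_\beta$ on $E$ and to $0$ off $E$; this is consistent on $A$. For the remaining $\beta$ let $q_\beta=\hat s(F^\beta(q))$, by recursion on the blocks. Then $q$ agrees with $p^{\alpha_i}$ on $N_{\alpha_i}$ for each $i$. In particular $r_{\alpha_i}(q)=0$.

We check \eqref{eq-K} at $q$ for distinct $\beta,\beta'$ in one block. If one of them lies outside $\bigcup_iA_{\alpha_i}$, it holds because $\hat s$ solves all relations. If both lie in one $A_{\alpha_i}$, it holds by saturation. Otherwise $\beta\in C_{\alpha_i}$ and $\beta'\in C_{\alpha_j}$ with $i\neq j$. Then either $c(\beta,\beta')=0$, or $\beta=\alpha_i$ and $c(\beta,\beta')=r$. In both cases the product vanishes. So $q\in K$, and consequently $(Tr_{\alpha_i})(q)=\gamma$ for all $i$.

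On the other hand $c(\alpha_i,\alpha_j)=r$, so the functions $r_{\alpha_i}$ are pairwise disjoint on $K$. Hence for every $k$,
$$k|\gamma|\leq\Big\|T\sum_{i<k}r_{\alpha_i}\Big\|\leq\|T\|\max_{D\times Z}|r|,$$
which is impossible.
\end{proof}

\begin{lemma}\label{local}
If $f_n\in C(K)$ and $\sum_n|f_n|\leq1$ pointwise, then there is $h\in C(K)$ with $\|Tf_n-hf_n\|\to0$.
\end{lemma}

\begin{proof}
The map $p\mapsto(f_n(p))_n$ is continuous from $K$ to $D$. The set $D$ is a retract of $[-1,1]^\N$: embed the cube affinely in $\ell_2$ and take nearest points. So by Tietze's theorem this map extends to a continuous $F:\Omega\to D$. Take a countable saturated $N=G\cup(A\times E)$ on which all $f_n$ and $Tf_n$ depend. Choose $\xi$ with $F_\xi=F$ and $S_\xi\cap A=\emptyset$, and let $\alpha\in S_\xi$ be as in Lemma \ref{rigid}.

For $a\in I$ define $z_a\in C(K)$ by $z_a(p)=p_\alpha(a)$. The vector space $\RR_\alpha=\{r_\alpha:r\in\RR\}$ contains $z_0$, all the functions $z_{e_n}-f_n$, and all finite sums $\sum t_az_a$ with $\sum t_aa=0$. Define an operator $\Phi$ on $C(K)$ by
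$$\Phi f=z_0\cdot Tf-f\cdot Tz_0.$$
If $u\in\RR_\alpha$ and $p\in K$, then $v=z_0(p)u-u(p)z_0$ belongs to $\RR_\alpha$ and vanishes at $p$. So $\Phi u(p)=Tv(p)=0$. Thus $\Phi$ vanishes on $\RR_\alpha$.

It follows that $a\mapsto\Phi z_a$ respects all linear dependences among the elements of $I=B_{\li}$. Hence it extends to a linear map $V:\li\to C(K)$, and $\|V\|\leq3\|\Phi\|$. Moreover $Ve_n=\Phi f_n$. By Propositions \ref{free} and \ref{ros}(1), $\|\Phi f_n\|\to0$.

Let $\sigma$ be given by Lemma \ref{retraction} for $N$, $\F=\{Tz_0\}$ and $\alpha^*=\alpha$. Then $h=(Tz_0)\circ\sigma$ is continuous and $z_0\circ\sigma=1$. Composition with $\sigma$ does not change $f_n$ or $Tf_n$. Therefore $Tf_n-hf_n=(\Phi f_n)\circ\sigma$, which tends to zero uniformly.
\end{proof}

\begin{proposition}\label{few-op}
There is $h\in C(K)$ such that $f\mapsto Tf-hf$ is weakly compact. Thus $C(K)$ has few operators.
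\end{proposition}

\begin{proof}
Let $\tau:K\to[0,1]$ be $\pi$ followed by the projection of $K_0=L\times[0,1]$ onto $[0,1]$. It is open by Lemma \ref{connected}. Enumerate the nonempty open subintervals of $[0,1]$ with rational endpoints as $(J_k)_{k\in\N}$. For each $k$ choose pairwise disjoint norm one functions $\varphi_{k,n}\in C([0,1])$, $n\in\N$, vanishing off $J_k$. Put $g_{k,n}=\varphi_{k,n}\circ\tau$.

At most one $h\in C(K)$ satisfies
\begin{equation}\label{unique}
\lim_n\|Tg_{k,n}-hg_{k,n}\|=0\quad\text{for every }k.
\end{equation}
Indeed, if $|h-h'|>\varepsilon>0$ on a nonempty open set $O\subseteq K$, then $\tau[O]$ contains some $J_k$, and $\|(h-h')g_{k,n}\|\geq\varepsilon$ for all $n$.

Let $(f_n)$ be a pairwise disjoint sequence in $B_{C(K)}$. Arrange the functions $f_n/2$ and $2^{-k-2}g_{k,n}$, for $k,n\in\N$, in one sequence and apply Lemma \ref{local}. We get $h$ which satisfies \eqref{unique} and $\|Tf_n-hf_n\|\to0$. By uniqueness, $h$ does not depend on $(f_n)$. So $f\mapsto Tf-hf$ sends every bounded pairwise disjoint sequence to a norm null sequence. An operator on $C(K)$ with this property is weakly compact \cite[VI.2.17]{du}.
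\end{proof}

\begin{thebibliography}{99}

\bibitem{ah} S. Argyros, R. Haydon, \emph{Bourgain--Delbaen $\mathcal L_\infty$-spaces, the scalar-plus-compact property and related problems}, Proc. ICM 2018, Vol. III, 1477--1510.

\bibitem{ar} S. Argyros, T. Raikoftsalis, \emph{The cofinal property of the reflexive indecomposable Banach spaces}, Ann. Inst. Fourier 62 (2012), 1--45.

\bibitem{ak} A. Avil\'es, P. Koszmider, \emph{A $1$-separably injective space that does not contain $\li$}, Bull. Lond. Math. Soc. 50 (2018), 249--260.

\bibitem{du} J. Diestel, J. J. Uhl, \emph{Vector measures}, Amer. Math. Soc., 1977.

\bibitem{drew} L. Drewnowski, \emph{Copies of $\li$ in an operator space}, Math. Proc. Cambridge Philos. Soc. 108 (1990), 523--526.

\bibitem{farah} I. Farah, \emph{Dimension phenomena associated with $\beta\N$-spaces}, Topology Appl. 125 (2002), 279--297.

\bibitem{gm} W. T. Gowers, B. Maurey, \emph{The unconditional basic sequence problem}, J. Amer. Math. Soc. 6 (1993), 851--874.

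\bibitem{haydon} R. Haydon, \emph{A non-reflexive Grothendieck space that does not contain $\li$}, Israel J. Math. 40 (1981), 65--73.

\bibitem{few} P. Koszmider, \emph{Banach spaces of continuous functions with few operators}, Math. Ann. 330 (2004), 151--183.

\bibitem{kss} P. Koszmider, S. Shelah, M. \'Swi\c etek, \emph{There is no bound on sizes of indecomposable Banach spaces}, Adv. Math. 323 (2018), 745--783.

\bibitem{ks} P. Koszmider, Z. Silber, \emph{On subspaces of indecomposable Banach spaces}, arXiv:2408.12382.

\bibitem{kunen} K. Kunen, \emph{Set theory. An introduction to independence proofs}, North-Holland, 1980.

\bibitem{plebanek} G. Plebanek, \emph{A construction of a Banach space $C(K)$ with few operators}, Topology Appl. 143 (2004), 217--239.

\bibitem{rinot} A. Rinot, \emph{Complicated colorings}, Math. Res. Lett. 21 (2014), 1367--1388.

\bibitem{rosenthal} H. P. Rosenthal, \emph{On relatively disjoint families of measures, with some applications to Banach space theory}, Studia Math. 37 (1970), 13--36.

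\bibitem{shg} S. Shelah, \emph{Cardinal arithmetic}, Oxford University Press, 1994.

\bibitem{sh572} S. Shelah, \emph{Colouring and non-productivity of $\aleph_2$-c.c.}, Ann. Pure Appl. Logic 84 (1997), 153--174.

\bibitem{ss} S. Shelah, J. Stepr\=ans, \emph{A Banach space on which there are few operators}, Proc. Amer. Math. Soc. 104 (1988), 101--105.

\bibitem{sobczyk} A. Sobczyk, \emph{Projection of the space $(m)$ on its subspace $(c_0)$}, Bull. Amer. Math. Soc. 47 (1941), 938--947.

\bibitem{zippin} M. Zippin, \emph{Extension of bounded linear operators}, Handbook of the geometry of Banach spaces, Vol. 2, North-Holland, 2003, 1703--1741.

\end{thebibliography}

\end{document}
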